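\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\fD}{\mathrm{fD}}
\newcommand{\cO}{\mathcal O}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\pf}{\noindent{\it Proof:} }
\title{Volume and Singular Orbits of Pseudo-Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that drilling singular orbits out of a pseudo-Anosov flow multiplies the volume of a closed 3-manifold by at most $4$, and by at most $((p-1)/(p-2))^2$ if every drilled orbit has at least $p$ prongs. This gives a volume estimate for Dehn fillings of fibred hyperbolic manifolds that involves neither the lengths of the slopes nor the topology of the fibre. For example, it applies to all pseudo-Anosov open books and closed braids with fractional Dehn twist coefficients larger than $2$. We also bound the geodesic lengths of singular orbits by a universal multiple of the volume, with the optimal dependence on the number of prongs. Finally, we deduce that the smallest absolute fractional Dehn twist coefficient of an open book is bounded in terms of the underlying manifold alone, answering a question of Schmalian.
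\end{abstract}
\maketitle

\section{Introduction}\label{section:1}

Let $S$ be an oriented surface of finite type and let $\varphi$ be an orientation-preserving diffeomorphism of $S$ that is isotopic to a pseudo-Anosov map. The mapping torus $M_\varphi$ is hyperbolic \cite{Thu86}, and its volume and cusp geometry can be estimated from the combinatorics of $\varphi$ \cite{Bro03,FS14,Sch24}. Open books and complements of closed braids are Dehn fillings of mapping tori. The usual way to carry an estimate across a Dehn filling is to prove that the filling slopes are long. Schmalian \cite{Sch24} does this by comparing the shape of a cusp with the fractional Dehn twist coefficient $\fD(\varphi,R)$ at a boundary component $R\subset\partial S$. The comparison loses powers of $\chi(S)$, so all of its applications depend on the fibre. We show that, for questions about volume, the length of a slope can be replaced by the following integer, and that no dependence on the fibre then remains.

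\begin{definition}\label{definition:1}
The stable prongs of $\varphi$ at the ends of $S$ sweep out a family of parallel closed curves on each cusp torus of $M_\varphi$. This family is the \emph{degeneracy locus} \cite{GO89}. The \emph{prong number} of a slope is its geometric intersection number with the degeneracy locus.
\end{definition}

If we fill every cusp along a slope of prong number at least $2$, then the result carries a pseudo-Anosov flow, and the cores are orbits with these numbers of prongs. Our main theorem concerns arbitrary pseudo-Anosov flows. We write $\vol$ for simplicial volume, normalised to agree with hyperbolic volume on hyperbolic manifolds.

\begin{theorem}\label{theorem:2}
Let $M$ be a closed oriented 3-manifold with a pseudo-Anosov flow. Let $L$ be a union of singular orbits, each with at least $p\geq3$ prongs. Then
$$\vol(M)\leq\vol(M-L)\leq\Big(\frac{p-1}{p-2}\Big)^2\vol(M)\leq4\vol(M).$$
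\end{theorem}

In particular, the volumes of a closed pseudo-Anosov mapping torus and of its fully punctured version agree up to a factor of $4$. The hypothesis $p\geq3$ cannot be weakened. Indeed, removing $k$ regular closed orbits from such a mapping torus leaves a hyperbolic manifold of volume greater than $k$ \cite{Ada88}.

Earlier estimates for drilling and filling take geometric input, either the length of a slope or the length and tube radius of a geodesic \cite{NZ85,HK05,AST07,FKP08,Via26}. Such input is not available for an orbit of a flow, a difficulty pointed out by Parlak and Segerman \cite{PS26}. The lower bounds on volume that come from laminations \cite{Ago99,Kue11} use the Euler characteristic of the guts, which vanishes for pseudo-Anosov flows. We know of no earlier bound on $\vol(M-L)/\vol(M)$ that is independent of $M$, even for suspension flows.

Our first application is a topological counterpart of the Dehn filling estimate of Futer, Kalfagianni and Purcell \cite{FKP08}.

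\begin{theorem}\label{theorem:3}
Let $Y$ be obtained by filling some cusps of a pseudo-Anosov mapping torus $M_\varphi$ along slopes with prong numbers at least $p\geq3$. Then
$$\Big(1-\frac1{p-1}\Big)^2\vol(M_\varphi)\leq\vol(Y)\leq\vol(M_\varphi).$$
In particular, this holds with $p=\min_R\lceil|\fD(\varphi,R)|\rceil$ if $(S,\varphi)$ is an abstract open book decomposition of $Y$ and $|\fD(\varphi,R)|>2$ for every $R\subset\partial S$.
\end{theorem}

The corresponding estimate in \cite[Proposition 22]{Sch24} needs $|\fD(\varphi,R)|>2\pi(1+3216|\chi(S)|^5)+3$.

We next consider braids. For $\beta\in B_n$, let $M_\beta$ be its mapping torus and $\hat\beta$ its closure. Let $\lambda(\beta)$ be the least number of factors needed to write a conjugate of $\beta$ as a product of powers of half twists on consecutive strands.

\begin{theorem}\label{theorem:4}
Let $\beta\in B_n$ be pseudo-Anosov with $|\fD(\beta)|>2$. This inequality holds whenever the Dehornoy floor satisfies $|\lfloor\beta\rfloor_D|\geq4$. Then
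$$\tfrac14\vol(M_\beta)\leq\vol(S^3-\hat\beta)\leq\vol(M_\beta).$$
Consequently $\lambda(\beta)/A\leq\vol(S^3-\hat\beta)\leq A\lambda(\beta)$ for a constant $A=A(n)$.
\end{theorem}

Volumes of closed 3-braids were estimated in \cite{FKP10}. For general $n$, the second conclusion is proved in \cite[Theorem 4]{Sch24} when $|\lfloor\beta\rfloor_D|\geq7(1+3216(n-1)^5)+4$.

The same method controls the singular orbits themselves. Li \cite{Li26} recently showed that their lengths are bounded on any given closed atoroidal manifold, by an argument that does not give an explicit bound. For hyperbolic manifolds we obtain a universal inequality.

\begin{theorem}\label{theorem:5}
Let $M$ be a closed oriented hyperbolic 3-manifold with a pseudo-Anosov flow. Suppose the singular orbits $\gamma_i$ have $p_i$ prongs and are freely homotopic to closed geodesics of lengths $\ell_i$. Then
$$\sum_i(p_i-2)^2\,\ell_i\leq8\vol(M).$$
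\end{theorem}

The exponent $2$ is optimal, and the constant $8$ cannot be replaced by $3.5$; see section \ref{section:7}. Finally, we use theorem \ref{theorem:5} to answer \cite[Question 27]{Sch24}. Here $\sys$ is the length of a shortest closed geodesic.

\begin{theorem}\label{theorem:6}
For every 3-manifold $M$ there is a constant $N_M$ such that every abstract open book decomposition $(S,\varphi)$ of $M$ with $\chi(S)<0$ has a component $R\subset\partial S$ with $|\fD(\varphi,R)|\leq N_M$. If $M$ is hyperbolic, we may take
$$N_M=\max\big\{4,\ 2+\sqrt{8\vol(M)/\sys(M)}\big\}.$$
\end{theorem}

Such a bound was proved for connected bindings by Hedden and Mark \cite{HM18}, and for pages of fixed Euler characteristic in \cite[Theorem 5]{Sch24}. Li's finiteness theorem \cite{Li26} yields a non-explicit bound for closed atoroidal $M$.

The idea behind theorem \ref{theorem:2} is to move the edges of a fundamental cycle of $M$ off $L$, choosing at random on which side of each singular orbit they pass. We do this so that a triangle is pierced by $L$ at most once, and with probability at most $1/(p-2)$. A pierced tetrahedron is then replaced by two or four tetrahedra of $M-L$.

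Throughout, 3-manifolds are connected, oriented and compact, with empty or toroidal boundary. We often identify such a manifold with its interior. All chains have real coefficients.

\section{Acknowledgements}\label{section:2}

Several ideas below are borrowed. The fact that a simplex sees only boundedly many branchings of a lamination goes back to Kneser. It is central to work of Gabai \cite{Gab99}, Agol \cite{Ago99} and Li \cite{Li26}, and Calegari \cite{Cal00} studied simplicial volume in the presence of a foliation. Smearing is due to Thurston \cite{Thu79}. The reduction of theorem \ref{theorem:6} to the pieces of the monodromy follows \cite[Section 8]{Sch24}.

\section{Background on Simplicial Volume}\label{section:3}

The \emph{simplicial volume} $\|Y\|$ is the infimum of the $\ell^1$-norms of singular cycles representing $[Y,\partial Y]$. We put $\vol(Y):=v_3\|Y\|$, where $v_3=1.0149\ldots$ is the volume of a regular ideal tetrahedron.

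\begin{theorem}\label{theorem:7}\cite{Gro82,Thu79}
\begin{enumerate}
\item If $Y$ is hyperbolic, then $\vol(Y)$ is its hyperbolic volume. If $Y$ is Seifert fibred, then $\vol(Y)=0$.
\item Dehn filling does not increase $\vol$.
\item Let $Y$ be hyperbolic, and let $Y_n$ be fillings of a fixed set of cusps along slopes whose lengths tend to infinity. Then $Y_n$ is hyperbolic for large $n$ and $\vol(Y_n)\to\vol(Y)$. The translation length in $Y_n$ of each element of $\pi_1(Y)$ converges to its translation length in $Y$.
\end{enumerate}
\end{theorem}

For a set $Z$, let $C_*(Z)$ be the oriented chain complex of the full simplex on $Z$, with the $\ell^1$-norm. Tuples with a repeated entry are zero, and $C_*(Z)$ is a resolution of $\RR$. We use the following standard description of simplicial volume by cocycles.

\begin{lemma}\label{lemma:8}
Let $E$ be an aspherical 3-manifold with incompressible boundary and let $\Gamma=\pi_1(E)$. Let $V$ be the disjoint union of a non-empty free $\Gamma$-set and the set of components of $\partial\widetilde E$. Let $r:\widetilde E\to V$ be an equivariant function that sends all points of a boundary component to that component. For each $\varepsilon>0$ there is a $\Gamma$-invariant alternating cocycle $c:V^4\to\RR$ with
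$$|c|\leq1+\varepsilon\qquad\text{and}\qquad\langle r^*c,[E,\partial E]\rangle=\|E\|.$$
\end{lemma}

\pf Here $r^*c$ evaluates $c$ on the vertices of a lifted singular simplex, so it vanishes on simplices in $\partial E$. If $E$ is hyperbolic, we map $V$ equivariantly to $\HH^3\cup\partial\HH^3$ and take $c$ to be signed volume divided by $v_3$.

In general we use three facts about bounded cohomology \cite[Chapters 4, 5 and 7]{Frg17}. First, by duality some class $\xi\in H^3_b(E,\partial E)$ of norm at most $1$ pairs with $[E,\partial E]$ to give $\|E\|$. Second, $\Gamma$ acts on $V$ with amenable stabilisers, so invariant bounded alternating cochains on $V$ compute $H_b^*(E)$ isometrically, via $r^*$. Choose $c$ with $|c|\leq1+\varepsilon$ representing the image of $\xi$. Third, $H_b^2(\partial E)=0$, so $H^3_b(E,\partial E)\to H^3_b(E)$ is injective. Hence $r^*c$ represents $\xi$. $\square$

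\section{Background on Pseudo-Anosov Flows}\label{section:4}

A pseudo-Anosov flow preserves two transverse singular foliations, called stable and unstable. At a singular orbit there are locally $p\geq3$ stable half-leaves, called \emph{prongs}, and at a regular orbit there are two. We use the topological definition \cite{BM25}, and we do not assume transitivity.

\begin{theorem}\label{theorem:9}\cite{Fri83}, see also \cite[Theorem 5.1]{AT24}.
Fill every cusp of a pseudo-Anosov mapping torus along a slope with prong number at least $2$. The resulting closed manifold carries a pseudo-Anosov flow. The cores are closed orbits, and their numbers of prongs are the prong numbers of the slopes.
\end{theorem}

Suppose $\varphi$ fixes a boundary component $R$ pointwise and has $m$ prongs there. The corresponding cusp has a basis consisting of $R$ and the suspension $\mu_R$ of a point of $R$. Filling along all the $\mu_R$ gives the open book $(S,\varphi)$. By the definition of the fractional Dehn twist coefficient \cite{HKM07}, the degeneracy locus is homologous to $m\mu_R\pm m\,\fD(\varphi,R)R$. Hence
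\begin{equation}\label{equation:1}
\text{the prong number of }\mu_R\text{ is }m\,|\fD(\varphi,R)|\geq|\fD(\varphi,R)|.
\end{equation}

\begin{theorem}\label{theorem:10}\cite{FM01,BM25}
Lift a pseudo-Anosov flow on a closed manifold $M$ to the universal cover $\widetilde M$.
\begin{enumerate}
\item The space of lifted orbits is a plane, and $\widetilde M$ is a line bundle over it.
\item There are countably many closed orbits. A point over a closed orbit has infinite cyclic stabiliser, generated by that orbit. Other points have trivial stabiliser.
\item The foliations project to transverse singular foliations of the plane. A stable leaf meets an unstable leaf at most once, and contains at most one point over a closed orbit.
\item The stable leaf through a $p$-pronged point is a properly embedded union of $p$ rays.
\end{enumerate}
\end{theorem}

We now fix notation. Let $L$ be a non-empty union of singular orbits in $M$, and let $K$ be a union of other closed orbits. We take $K=\emptyset$ except in proposition \ref{proposition:19}. Put
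$$Y=M-K,\qquad X=Y-L,\qquad G=\pi_1(Y),\qquad\Gamma=\pi_1(X),\qquad N=\ker(\Gamma\to G).$$
Let $\cO$ be the orbit space of $\widetilde Y$. It is a plane, being the universal cover of the plane of theorem \ref{theorem:10} with the points over $K$ removed. The group $G$ acts on it preserving orientation. The points over $L$ form a closed discrete set $\Sigma\subset\cO$, and $N=\pi_1(\cO-\Sigma)$.

The stable leaf through $v\in\Sigma$ is its \emph{star}, and the components of the complement of the star are the $p_v$ \emph{sectors} of $v$. Stars are properly embedded and pairwise disjoint, and an unstable segment meets each star at most once.

Let $U\subset\cO$ be the set of points that lie on no star and have trivial stabiliser. It is dense, since the stars meet a product chart in countably many segments. Put $W=U\cup\Sigma$. For distinct $v,w\in\Sigma$ and $a\in W-\{v,w\}$ we have:
\begin{equation}\label{equation:2}
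\text{if $a$ and $w$ are in different sectors of $v$, then $a$ and $v$ are in the same sector of $w$.}
\end{equation}
Indeed, the closure of the sector of $v$ containing $a$ is connected and misses the star of $w$.

Call $v\in\Sigma$ a \emph{branch point} of a set $A\subset W-\{v\}$ if $A$ meets at least three sectors of $v$.

\begin{lemma}\label{lemma:11}
A triple has at most one branch point. Suppose a quadruple has two branch points $u$ and $v$. Then it has no others, it meets exactly three sectors of each, and it can be ordered $x_0,x_1,x_2,x_3$ so that:
\begin{itemize}
\item[-] $x_2,x_3$ and $v$ lie in one sector of $u$;
\item[-] $x_0,x_1$ and $u$ lie in one sector of $v$.
\end{itemize}
\end{lemma}

\pf Let $u\neq v$ be branch points of $A$. Let $A_u$ be the set of points of $A$ outside the sector of $u$ containing $v$, and define $A_v$ symmetrically. Each of these sets has at least two points, and they are disjoint by \eqref{equation:2}. So $|A|\geq4$. If $|A|=4$, then $A_u=\{x_0,x_1\}$ and $A_v=\{x_2,x_3\}$ give the stated ordering. Each triple in $A$ then has $u$ or $v$ as its branch point, so there is no third. $\square$

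\section{Straight Arcs}\label{section:5}

An \emph{arc} is a path in $\cO$ between distinct points of $W$ whose interior avoids $\Sigma$. We consider arcs up to homotopy through such paths, relative to the endpoints. In this section we select one homotopy class of arcs between any two points, in such a way that few triangles enclose a point of $\Sigma$.

For $v\in\Sigma$, let $D_v$ be a regular Euclidean $p_v$-gon inscribed in the unit circle. Label its vertices by the sectors of $v$, in anticlockwise order. Each $g\in G$ induces an isometry $D_v\to D_{gv}$. A \emph{marking} $\omega=(z_v)_{v\in\Sigma}$ is a choice of interior points $z_v\in D_v$ lying on no diagonal. Given a marking, define $\pr_v:W\to D_v$ by sending $v$ to $z_v$, and every other point to the vertex labelled by its sector.

Let $F\subset\Sigma$ be finite and non-empty. The stars of $F$ cut $\cO$ into simply connected regions, and each vertex of $D_v$, for $v\in F$, corresponds to a region adjacent to the star of $v$. Glue the polygons $D_v$ together at vertices that correspond to the same region. Since stars separate, the result $Q_F$ is a tree of convex polygons.

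A point of $U$ determines a vertex of $Q_F$, and $v\in F$ determines the point $z_v$. The geodesic in $Q_F$ between two such points $a$ and $b$ is the union of the non-degenerate segments $[\pr_va,\pr_vb]$. Its interior avoids the marked points.

An arc with endpoints in $U\cup F$, transverse to the stars of $F$, has a \emph{trace} in $Q_F$. Each crossing of a prong of $v$ is recorded by the corresponding side of $D_v$, and an endpoint at $v$ is recorded by a segment between a vertex of $D_v$ and $z_v$. The regions and the open prongs are simply connected. So, by van Kampen's theorem, two such arcs are homotopic in the complement of $F$ if and only if their traces are homotopic in the complement of the marked points.

\begin{definition}\label{definition:12}
An arc is \emph{straight} for $\omega$ if its trace is homotopic to the geodesic in $Q_F$, for every finite non-empty $F\subset\Sigma$ such that its endpoints lie in $U\cup F$. A point $v\in\Sigma$ \emph{hits} a triple $T\subset W-\{v\}$ if $z_v$ lies in the triangle spanned by $\pr_v(T)$.
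\end{definition}

If $v$ hits $T$, then $v$ is the branch point of $T$. So at most one point hits a given triple.

\begin{lemma}\label{lemma:13}
Let $a,b\in W$ and $y\in U$ be distinct. Let $\alpha$ and $\beta$ be straight arcs from $a$ to $y$ and from $y$ to $b$.
\begin{enumerate}
\item If $\{a,y,b\}$ is not hit, then $\alpha\beta$ is straight.
\item Suppose $v$ hits $\{a,y,b\}$ and $\eta$ is a straight arc from $y$ to $v$. Let $\nu$ be the loop at $y$ that follows $\eta$, circles $v$ once, and returns along $\eta$. Then one of the arcs $\alpha\nu^{\pm1}\beta$ is straight.
\end{enumerate}
\end{lemma}

\pf The three geodesics between $a,y,b$ in $Q_F$ form a tripod, possibly with its centre replaced by a Euclidean triangle in one polygon. If no marked point lies in the interior of this triangle, the trace of $\alpha\beta$ is homotopic to the geodesic. This proves (1). It also verifies (2) for those $F$ that omit $v$, since then $\nu$ is null-homotopic in $\cO-F$.

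If $v\in F$, the triangle lies in $D_v$ and encloses $z_v$. The trace of $\nu$ runs along the leg of the tripod from $y$ to $D_v$, circles $z_v$, and returns. So inserting $\nu^{\pm1}$ moves the trace of $\alpha\beta$ across the triangle. The required sign depends only on the orientation of the triangle, and not on $F$. $\square$

\begin{lemma}\label{lemma:14}
Any two distinct points $a,b\in W$ are joined by a straight arc, unique up to homotopy. Its homotopy class depends only on the positions of finitely many $z_v$ relative to the diagonals of $D_v$. In particular, only finitely many classes arise as $\omega$ varies.
\end{lemma}

\pf Any two arcs from $a$ to $b$ lie in the interior of a closed disc $B$ that meets $\Sigma$ and has $\partial B\cap\Sigma=\emptyset$. Put $F=B\cap\Sigma$. If both arcs are straight, they are homotopic in $\cO-F$. This space deformation retracts to $B-F$, which misses $\Sigma$. Uniqueness follows.

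Call an arc from $y\in U$ \emph{elementary} if it consists of a non-singular unstable segment followed by a segment of a stable leaf. If it ends along a prong, we push it slightly to one side. An elementary arc crosses each star at most once, so its trace uses at most one side of each polygon, and it is straight for every marking. Moreover, if it crosses the star of $v$, then there is an elementary arc from $y$ to $v$: turn onto the prong at the crossing.

Two points of $U$ in one product chart are joined by an elementary arc, and every point of $\Sigma$ is the end of one. Hence there is a chain of distinct points $a=y_0,y_1,\ldots,y_n=b$, with $y_1,\ldots,y_{n-1}\in U$, in which consecutive points are joined by elementary arcs. For $i\geq1$ we may take the arc to run from $y_i$ to $y_{i+1}$.

Suppose we have a straight arc from $a$ to $y_i$, where $1\leq i<n$. If $\{a,y_i,y_{i+1}\}$ is not hit, extend it by lemma \ref{lemma:13}(1). If this triple is hit by $v$, then the elementary arc from $y_i$ to $y_{i+1}$ crosses the star of $v$. So there is a straight arc from $y_i$ to $v$, and we extend by lemma \ref{lemma:13}(2).

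The construction consults $z_v$ only when $v$ is the branch point of one of the triples $\{a,y_i,y_{i+1}\}$, and these triples do not depend on $\omega$. $\square$

Let $V$ consist of the lifts of points of $U$ to the universal cover of $\cO-\Sigma$, together with the cusps of this cover lying over $\Sigma$. Then $\Gamma$ acts on $V$, freely on the lifts of $U$, and $V/N=W$. The cusps correspond equivariantly to those boundary components of the universal cover of $X$ that lie over $L$.

Homotopy classes of arcs from $a$ to $b$ correspond to $N$-orbits of pairs of lifts $(\tilde a,\tilde b)$. Call a pair \emph{straight} if it comes from a straight arc. Call a finite subset of $W$ \emph{clear} if it meets $U$ and none of its triples is hit.

\begin{corollary}\label{corollary:15}
A clear set has a lift to $V$ in which every pair is straight. This lift is unique up to the action of $N$.
\end{corollary}

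\pf Pick a point $y\in U$ of the set and a lift $\tilde y$. By lemma \ref{lemma:14}, every other point $a$ has a unique lift $\tilde a$ such that $(\tilde y,\tilde a)$ is straight. The remaining pairs are straight by lemma \ref{lemma:13}(1). $\square$

\section{Proof of Theorem \ref{theorem:2}}\label{section:6}

In this section $K=\emptyset$, so $G=\pi_1(M)$. Let $\overline C_*=C_*(V)_N$ be the complex of $N$-coinvariants, with the quotient norm. It is a complex of $G$-modules.

For a clear tuple, write $\langle a_0,\ldots,a_k\rangle\in\overline C_k$ for the class of its straight lift. By corollary \ref{corollary:15}, its boundary is given by the usual formula.

\begin{lemma}\label{lemma:16}
There is a $G$-equivariant, augmentation-preserving chain map $\Theta:C_k(U)\to\overline C_k$, defined for $k\leq3$, whose norm in degree $3$ is at most $((p-1)/(p-2))^2$.
\end{lemma}

\pf We first fix a marking $\omega$ and define a chain map $\Theta_\omega$. Let $\sigma=[x_0,\ldots,x_k]$ be a simplex with distinct vertices in $U$. Let $H$ be the set of points of $\Sigma$ that hit some triple in $\sigma$. If $H=\emptyset$, put $\Theta_\omega\sigma=\langle x_0,\ldots,x_k\rangle$. In the other cases we use the following observation:
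\begin{equation}\label{equation:3}
\text{if $w$ hits a triple contained in $\sigma\cup H$, then $w\in H$.}
\end{equation}
Indeed, for $v\in H-\{w\}$, some $x_i$ lies outside the sector of $v$ containing $w$, and then $\pr_w(v)=\pr_w(x_i)$ by \eqref{equation:2}. So the given triple has the same image in $D_w$ as a triple in $\sigma$.

If $k=2$ and $H=\{v\}$, put
$$\Theta_\omega\sigma=\langle v,x_1,x_2\rangle+\langle x_0,v,x_2\rangle+\langle x_0,x_1,v\rangle.$$
These triples are clear by \eqref{equation:3}, and the sum has the required boundary.

Now let $k=3$. A point $v\in H$ hits exactly two faces of $\sigma$. If $\pr_v(\sigma)$ has three points, this is immediate. If it has four, then $z_v$ lies in a convex quadrilateral and off its diagonals, so it lies in exactly two of the four inscribed triangles.

If $H=\{u\}$, order the vertices so that the two faces hit by $u$ share the edge $[x_0,x_1]$. Put
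$$\Theta_\omega\sigma=\langle u,x_1,x_2,x_3\rangle+\langle x_0,u,x_2,x_3\rangle.$$
These quadruples are clear by \eqref{equation:3}, because the faces $\{x_i,x_2,x_3\}$, $i=0,1$, are not hit.

If $H=\{u,v\}$, order the vertices as in lemma \ref{lemma:11}. Then $u$ hits the faces containing $[x_0,x_1]$, and $v$ hits those containing $[x_2,x_3]$. Put
$$\Theta_\omega\sigma=\langle u,x_1,v,x_3\rangle+\langle u,x_1,x_2,v\rangle+\langle x_0,u,v,x_3\rangle+\langle x_0,u,x_2,v\rangle.$$
Each term has the form $\{u,v,x_i,x_j\}$ with $i\leq1$ and $j\geq2$. By \eqref{equation:3}, only $u$ or $v$ could hit one of its triples. They do not, since $\pr_u(v)=\pr_u(x_j)$ and $\pr_v(u)=\pr_v(x_i)$.

To check the boundary, write both formulae as a join $A*B$. Here $A=[u,x_1]+[x_0,u]$, and $B$ is either $[x_2,x_3]$ or $[v,x_3]+[x_2,v]$. Then
$$\partial(A*B)=(x_1-x_0)*B+A*(x_3-x_2).$$
For $j=2,3$ we have $\Theta_\omega[x_0,x_1,x_j]=A*x_j+\langle x_0,x_1,u\rangle$. So the second term above equals $\Theta_\omega[x_0,x_1,x_3]-\Theta_\omega[x_0,x_1,x_2]$. In the same way, the first term equals $\Theta_\omega[x_1,x_2,x_3]-\Theta_\omega[x_0,x_2,x_3]$. Thus $\Theta_\omega$ is a chain map.

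The definition does not depend on which admissible ordering we use, so $\Theta_{g\omega}(g\sigma)=g\Theta_\omega(\sigma)$ for $g\in G$. Also $\|\Theta_\omega\sigma\|\leq2^{|H|}$ in degree $3$.

We now choose $\omega$ at random. View $D_v$ as an ideal polygon in the Klein model of the hyperbolic plane. It has area $(p_v-2)\pi$, and every triangle spanned by three of its vertices has area $\pi$. Choose the points $z_v$ independently, each according to normalised hyperbolic area. This probability measure is $G$-invariant, and
\begin{equation}\label{equation:4}
\text{a triple with branch point $v$ is hit with probability }\frac1{p_v-2}.
\end{equation}
Let $\Theta\sigma$ be the expected value of $\Theta_\omega\sigma$. It is a finite sum by lemma \ref{lemma:14}, so $\Theta$ is an equivariant chain map.

Put $q=1/(p-2)$ and let $\sigma$ be a 3-simplex. If $\sigma$ has at most one branch point $v$, then $v\in H$ with probability at most $2q$, and $\|\Theta\sigma\|\leq1+2q$. If it has two, then by lemma \ref{lemma:11} each lies in $H$ with probability at most $q$. These events are independent, so $\|\Theta\sigma\|\leq(1+q)^2$. Finally, $1+q=(p-1)/(p-2)$. $\square$

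It remains to show that $\Theta$ preserves the fundamental class. This is forced by the next lemma.

\begin{lemma}\label{lemma:17}
The complex $\overline C_*$ is a resolution of $\RR$.
\end{lemma}

\pf The group $N=\pi_1(\cO-\Sigma)$ is free, with a basis consisting of one meridian for each point of $\Sigma$. The stabilisers in $N$ of the cusps are the conjugates of the corresponding cyclic free factors. So distinct points of $V$ have stabilisers that intersect trivially. As $N$ is torsion-free, it acts freely on finite subsets of $V$ with at least two elements. Hence $C_{*\geq1}(V)$ is a free $\RR[N]$-resolution of the kernel $I$ of the augmentation $C_0(V)\to\RR$.

By Shapiro's lemma, $H_j(N;C_0(V))\to H_j(N;\RR)$ is an isomorphism for all $j\geq1$. The long exact sequence then shows that $H_j(N;I)=0$ for $j\geq1$ and that $I_N\to\overline C_0$ is injective. The first statement gives $H_k(\overline C_*)=0$ for $k\geq2$, and the second gives $H_1(\overline C_*)=0$. Finally $H_0(\overline C_*)=\RR$, since taking coinvariants is right exact. $\square$

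{\it Proof of theorem \ref{theorem:2}:} The first inequality is theorem \ref{theorem:7}(2). Let $E$ be the exterior of $L$. Its interior is covered by $(\cO-\Sigma)\times\RR$, so $E$ is aspherical, and its boundary is incompressible. Choose $r:\widetilde E\to V$ and $c$ as in lemma \ref{lemma:8}. We regard $c$ as a $G$-invariant cocycle on $\overline C_3$.

We compare two equivariant chain maps into $\overline C_*$. For the first, choose an equivariant function $\widetilde M\to U$. Apply it to the vertices of a singular simplex and then apply $\Theta$. Since singular chains on $\widetilde M$ are free over $\RR[G]$, lemma \ref{lemma:17} lets us extend the result to a chain map $\Theta_1$ in all degrees.

For the second, triangulate $M$ with $E$ as a subcomplex. Given a simplex of $\widetilde M$ lying over $E$, lift it to $\widetilde E$ and apply $r$ to its vertices. On the tube about the orbit $v\in\Sigma$, send vertices to $v$ and all higher simplices to zero. These rules agree over $\partial E$, and define a chain map $\Theta_0$ on simplicial chains. By construction
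$$c(\Theta_0[M])=\langle r^*c,[E,\partial E]\rangle=\|E\|.$$

The simplicial chains of $\widetilde M$ form a free resolution of $\RR$. So, by lemma \ref{lemma:17}, $\Theta_0$ is equivariantly chain homotopic to the restriction of $\Theta_1$. It follows that $c(\Theta_1z)=\|E\|$ for every singular fundamental cycle $z$ of $M$. By lemma \ref{lemma:16},
$$\|E\|\leq(1+\varepsilon)\Big(\frac{p-1}{p-2}\Big)^2\|z\|.$$
Take the infimum over $z$ and $\varepsilon$. $\square$

\section{Applications to Hyperbolic Geometry}\label{section:7}

We begin with the two Dehn filling theorems from the introduction.

{\it Proof of theorem \ref{theorem:3}:} The upper bound is theorem \ref{theorem:7}(2). Choose a sequence of slopes on the unfilled cusps, if there are any, with prong numbers at least $2$ and lengths tending to infinity. Let $M_n$ and $X_n$ be the corresponding fillings of $Y$ and $M_\varphi$. By theorem \ref{theorem:9}, $M_n$ carries a pseudo-Anosov flow, and $X_n$ is the complement of some orbits with at least $p$ prongs. Theorems \ref{theorem:2} and \ref{theorem:7} give
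$$\vol(Y)\geq\vol(M_n)\geq\Big(\frac{p-2}{p-1}\Big)^2\vol(X_n)\longrightarrow\Big(\frac{p-2}{p-1}\Big)^2\vol(M_\varphi).$$
The statement about open books follows from \eqref{equation:1}. $\square$

{\it Proof of theorem \ref{theorem:4}:} The $n$-punctured disc with monodromy $\beta$ is an open book decomposition of $S^3-\hat\beta$, so theorem \ref{theorem:3} applies with $p=3$. The assertion about the Dehornoy floor follows from $\lfloor\beta\rfloor_D\leq\fD(\beta)\leq\lfloor\beta\rfloor_D+1$ \cite{Mal05}. Finally, De Capua proved that $\lambda(\beta)/A'\leq\vol(M_\beta)\leq A'\lambda(\beta)$ for pseudo-Anosov $\beta$ and some $A'=A'(n)$; see \cite[Proposition 3.2.10]{Cap16} and \cite[Section 7]{Sch24}. Take $A=4A'$. $\square$

The figure-eight knot shows how far our estimates could be improved. Its degeneracy locus consists of two meridians, so the slope $1/n$ has prong number $p=2n$. Its cusp is a rectangle with side ratio $2\sqrt3$, so this slope has normalised length $\hat L$ with $\hat L^2\sim2\sqrt3\,n^2$. By \cite{NZ85}, the core has length $\ell\sim2\pi/\hat L^2$, and the volume lost in filling is asymptotic to $\pi^2/\hat L^2$.

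Thus $(p-2)^2\ell\to4\pi/\sqrt3=7.25\ldots$, while the volume tends to $2.02\ldots$. This proves the claims made after theorem \ref{theorem:5}. The volume lost has order $p^{-2}$, whereas theorem \ref{theorem:2} allows a loss of order $p^{-1}$. We have not closed this gap.

\begin{question}\label{question:18}
Is there a universal constant $C$ such that $\vol(M-L)\leq(1+Cp^{-2})\vol(M)$ in theorem \ref{theorem:2}?
\end{question}

In the next section we need a version of theorem \ref{theorem:5} for partial fillings. That theorem is proved in section \ref{section:9}. Hyperbolicity of fillings far from the degeneracy locus is familiar, see for example \cite{IK17}, but straight arcs give a short proof in the generality we need.

\begin{proposition}\label{proposition:19}
Let $Y$ be obtained by filling some cusps of a pseudo-Anosov mapping torus $X$ along slopes with prong numbers $p_i\geq5$. Then $Y$ is hyperbolic, and $p_i\leq2+\sqrt{8\vol(Y)/\sys(Y)}$ for every $i$.
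\end{proposition}

\pf Fill the remaining cusps as in the proof of theorem \ref{theorem:3}, with cores $K$. We are then in the setting of section \ref{section:4}, with $L$ the cores of the original filling. The universal cover of $Y$ is $\RR^3$, so $Y$ is irreducible. It is not Seifert fibred, since $\vol(Y)>0$ by theorem \ref{theorem:3}.

We claim that an element $g\neq1$ of $G$ fixes at most one point of $\Sigma$. Suppose it fixes two. It permutes the finitely many classes of arcs between them that are straight for some marking. So a power $g^k\neq1$ preserves one of these classes. This power then has a lift to $\Gamma$ fixing two distinct cusps, which is impossible because $X$ is hyperbolic.

It follows that if $g\neq1$ fixes $v\in\Sigma$, then its centraliser fixes $v$ and so is cyclic. Hence any subgroup $Z=\langle a,b\rangle\cong\mathbb Z^2$ of $G$ acts freely on $\Sigma$.

Pick $x\in U$, and consider the $Z$-translates of the triples $\{x,ax,abx\}$ and $\{x,bx,abx\}$. Each $v\in\Sigma$ is the branch point of at most two of them. Their triangles have total area at most $2\pi$, while $D_v$ has area at least $3\pi$. So there is a $Z$-invariant marking for which all these triples are clear.

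Choose a lift $\tilde x$ of $x$. Let $\tilde a,\tilde b\in\Gamma$ be the lifts of $a,b$ for which $(\tilde x,\tilde a\tilde x)$ and $(\tilde x,\tilde b\tilde x)$ are straight. Since the marking is invariant, $(\tilde a\tilde x,\tilde a\tilde b\tilde x)$ and $(\tilde b\tilde x,\tilde b\tilde a\tilde x)$ are straight. By lemma \ref{lemma:13}(1), so are $(\tilde x,\tilde a\tilde b\tilde x)$ and $(\tilde x,\tilde b\tilde a\tilde x)$. Uniqueness gives $\tilde a\tilde b=\tilde b\tilde a$.

Thus $Z$ lifts to a subgroup of $\Gamma$, which must be peripheral. The filled cusps have cyclic image in $G$, so $Z$ is peripheral in $Y$. By geometrisation, $Y$ is hyperbolic.

The cores $L$ are non-trivial and have cyclic centralisers, so they are homotopic to closed geodesics in $Y$. Apply theorem \ref{theorem:5} to the closed fillings $M_n$ and pass to the limit using theorem \ref{theorem:7}(3). This gives $(p_i-2)^2\sys(Y)\leq8\vol(Y)$. $\square$

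\section{Open Book Decompositions of a Fixed Manifold}\label{section:8}

We use the following classical facts, for which see \cite{Mar22}. Count $S^3$ and $S^2\times S^1$ as lens spaces. A Seifert fibred manifold other than a lens space or a solid torus has finitely many Seifert fibrations up to isomorphism. If it has non-empty incompressible boundary and is not an interval bundle over a torus or Klein bottle, then its fibration is unique up to isotopy.

{\it Proof of theorem \ref{theorem:6}:} If $M$ is reducible, a lens space or a solid torus, put $N_M=4$. Otherwise let $N_M$ be the largest of the following numbers:
\begin{itemize}
\item[-] the number $4$;
\item[-] $2+\sqrt{8\vol(Z)/\sys(Z)}$, for each hyperbolic JSJ piece $Z$ of $M$;
\item[-] the multiplicities of the singular fibres in all Seifert fibrations of JSJ pieces of $M$.
\end{itemize}
Suppose that $|\fD(\varphi,R)|>N_M$ for every $R\subset\partial S$.

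The suspension of the canonical reducing curves of $\varphi$ cuts $M_\varphi$ into pieces $X_j$. Each is the mapping torus of a pseudo-Anosov or periodic map on a surface of negative Euler characteristic. The coefficient $\fD(\varphi,R)$ is, by definition, computed in the piece containing $R$. The same tori cut $M$ into Dehn fillings $Y_j$ of the $X_j$.

If $X_j$ is pseudo-Anosov, then its filling slopes have prong numbers at least $5$ by \eqref{equation:1}. So $Y_j$ is hyperbolic by proposition \ref{proposition:19}.

If $X_j$ is periodic, then it is Seifert fibred over an orientable orbifold of negative Euler characteristic. The slope $\mu_R$ meets the fibre slope a number of times equal to the numerator of $|\fD(\varphi,R)|$. So the fibration extends to $Y_j$, and the core at $R$ is a singular fibre of multiplicity at least $|\fD(\varphi,R)|>4$. The base of $Y_j$ arises from that of $X_j$ by replacing boundary circles with cone points. It is therefore not a disc with at most one cone point, an annulus without cone points, or a sphere with at most two cone points. So $Y_j$ is irreducible, has incompressible boundary, and is neither a lens space nor $T^2\times[0,1]$.

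It follows that $M$ is irreducible and is not a lens space or a solid torus. Moreover, its JSJ decomposition is obtained by discarding some of the tori between Seifert fibred pieces.

Now fix $R\subset\partial S$ and let $Y_j$ be the piece containing it. If $Y_j$ is hyperbolic, then it is a JSJ piece, and proposition \ref{proposition:19} and \eqref{equation:1} give $|\fD(\varphi,R)|\leq N_M$.

Otherwise $Y_j$ lies in a Seifert fibred JSJ piece $Z$. If $Y_j\neq Z$, then $Y_j$ has boundary, and it is not an interval bundle, because it has a singular fibre of multiplicity at least $5$. Its boundary tori are therefore vertical in $Z$, and by uniqueness its fibration extends over $Z$. In either case $Z$ has a singular fibre of multiplicity at least $|\fD(\varphi,R)|$. So again $|\fD(\varphi,R)|\leq N_M$, a contradiction. $\square$

\section{Lengths of Singular Orbits}\label{section:9}

In this section we prove theorem \ref{theorem:5}. Take $K=\emptyset$, let $L$ be the union of all the singular orbits, and identify $\widetilde M$ with $\HH^3$. Let $\Sigma_i\subset\Sigma$ be the $G$-orbit lying over $\gamma_i$. We will express $(p_i-2)\ell_i$ as the value of a cocycle on $[M]$, and then estimate that value by averaging over regular simplices.

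Choose a triangulation of $M$ transverse to $L$, whose lifted vertices project to distinct points of $U$. Choose an equivariant Borel function $\theta:\HH^3\to U$ that agrees with this projection on the vertices and takes finitely many values on each bounded set.

For $v\in\Sigma$ and $y_0,y_1,y_2\in\HH^3$, let $o_v(y_0,y_1,y_2)\in\{0,\pm1\}$ be the orientation of the triangle in $D_v$ with vertices $\pr_v\theta(y_j)$. It is zero if the triangle is degenerate. Then $o_v$ is an alternating cocycle, since it is signed area divided by $\pi$. Lemma \ref{lemma:11} gives
\begin{equation}\label{equation:5}
\sum_{v\in\Sigma}|o_v|\leq1.
\end{equation}

Let $\gamma_v$ be the generator of the stabiliser of $v\in\Sigma_i$ given by the flow. Let $h_v:\HH^3\to\RR$ be nearest point projection to the axis of $\gamma_v$, followed by an arclength coordinate with $h_v\circ\gamma_v=h_v+\ell_i$. For $g\in G$, the difference $h_{gv}\circ g-h_v$ is constant. For a finite tuple $\tau$ in $\HH^3$, let $b(\tau)$ be the centre of the smallest ball containing it.

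Suppose $f=(f_v)_{v\in\Sigma_i}$ is an equivariant family of 2-cocycles, of which only finitely many are non-zero on any given triangle. Put
$$T(f)=\sum_{v\in\Sigma_i}\delta\big(f_v\cdot(h_v\circ b)\big).$$
Since $\delta f_v=0$, adding a constant to $h_v$ does not change the summand. So $T(f)$ is a $G$-invariant 3-cocycle. Let $c_i=T\big((o_v)_{v\in\Sigma_i}\big)$.

\begin{lemma}\label{lemma:20}
We have $|\langle c_i,[M]\rangle|=(p_i-2)\ell_i$.
\end{lemma}

\pf We work with simplicial cochains of the lifted triangulation. Let $I_v(\tau)$ be the algebraic intersection number of a triangle $\tau$ with the lifted orbit $v$. Equivalently, it is the winding number about $v$ of the projection of $\partial\tau$ to $\cO$.

The value of $\delta(I_v\cdot(h_v\circ b))$ on a tetrahedron is, up to a global sign, a sum over the segments of the orbit $v$ inside it. Each segment contributes the value of $h_v\circ b$ on its exit face minus the value on its entry face. Summing over the tetrahedra of $M$ amounts to following one lifted orbit through one period, and the sum telescopes. So $\langle T(I),[M]\rangle=\pm\ell_i$.

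An edge $e$ projects to an arc in $\cO$. Close this arc up with the straight arc between its endpoints, and let $\psi_v(e)$ be the expected winding number about $v$ of the resulting loop. The family $\psi$ is equivariant. By lemma \ref{lemma:14}, only finitely many $\psi_v(e)$ are non-zero for each $e$.

Taking $F=\{v\}$ in definition \ref{definition:12}, we see that a triangle of straight arcs has winding number $o_v$ about $v$ if $v$ hits it, and $0$ otherwise. So \eqref{equation:4} gives
$$\delta\psi_v=I_v-\frac{o_v}{p_i-2}.$$
Finally, $T(\delta\psi)$ is the coboundary of
$$\sum_{v\in\Sigma_i}\Big(\delta\psi_v\cdot(h_v\circ b)-\delta\big(\psi_v\cdot(h_v\circ b)\big)\Big).$$
This cochain is $G$-invariant, as it too is unchanged by adding constants to the $h_v$. So $T(\delta\psi)$ vanishes on $[M]$, and the lemma follows. $\square$

Let $\mathcal G=\mathrm{Isom}^+(\HH^3)$, with Haar measure normalised so that $G\backslash\mathcal G$ has mass $\vol(M)$. Let $\Delta$ be a positively oriented compact regular tetrahedron. The next lemma is a form of Thurston's smearing construction.

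\begin{lemma}\label{lemma:21}
Let $c$ be a $G$-invariant alternating Borel cocycle on $(\HH^3)^4$ that is bounded on bounded sets. Then
$$\vol(\Delta)\,\langle c,[M]\rangle=\int_{G\backslash\mathcal G}c(g\Delta)\,dg.$$
\end{lemma}

\pf Cochains of this kind compute $H^*(M;\RR)$. Indeed, there is an equivariant Borel retraction of $\HH^3$ onto one $G$-orbit that moves points a bounded distance, and the prism formula shows that it induces a chain homotopy equivalence. So $c$ is a multiple of the signed volume cocycle plus a coboundary $\delta c'$, where $c'$ is a cochain of the same kind.

The formula is clear for the volume cocycle. For each face of $\Delta$, some element of $\mathcal G$ exchanges two of its vertices and fixes the third. Since $c'$ is alternating and the measure is right invariant, the integral of $c'$ over the translates of each face vanishes. So both sides are zero for $\delta c'$. $\square$

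{\it Proof of theorem \ref{theorem:5}:} Let $\Delta_0,\ldots,\Delta_3$ be the faces of $\Delta$ and let $\rho$ be its inradius. Let $\xi_j(t)$, $0\leq t\leq\rho$, be the unit tangent vectors of the segment from $b(\Delta)$ to $b(\Delta_j)$. Since $o_v$ is a cocycle,
$$c_i(g\Delta)=\sum_{v\in\Sigma_i}\sum_{j=0}^3(-1)^j\,o_v(g\Delta_j)\int_0^\rho dh_v(g\xi_j(t))\,dt.$$
Fix $v\in\Sigma_i$. Lemmas \ref{lemma:20} and \ref{lemma:21}, after unfolding the sum over $\Sigma_i=G/\langle\gamma_v\rangle$, give
\begin{equation}\label{equation:6}
\vol(\Delta)\,(p_i-2)\ell_i\leq\sum_{j=0}^3\int_0^\rho\int_{\langle\gamma_v\rangle\backslash\mathcal G}|o_v(g\Delta_j)|\,|dh_v(g\xi_j(t))|\,dg\,dt.
\end{equation}
Put $m_i=\int_{\langle\gamma_v\rangle\backslash\mathcal G}|o_v(g\Delta_j)|\,dg$. This does not depend on $j$, because the faces are congruent. By \eqref{equation:5}, $\sum_im_i\leq\vol(M)$.

For any $s>0$, the integrand in \eqref{equation:6} is at most $s|o_v(g\Delta_j)|+(|dh_v(g\xi_j(t))|-s)_+$. We integrate the second term over the unit tangent bundle of $\HH^3/\langle\gamma_v\rangle$.

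Let $u$ be the hyperbolic cosine of the distance to the axis. The volume element integrates to $2\pi\ell_iu\,du$, and the gradient of $h_v$ has length $1/u$. For a uniformly random unit vector, $|dh_v|$ is therefore uniform in $[0,1/u]$. So $(|dh_v|-s)_+$ has mean $(1-su)_+^2/2u$, and its integral is at most
$$\pi\ell_i\int_0^{1/s}(1-su)^2\,du=\frac{\pi\ell_i}{3s}.$$
Hence the inner integral in \eqref{equation:6} is at most
$$\inf_{s>0}\Big(sm_i+\frac{\pi\ell_i}{3s}\Big)=2\sqrt{\pi\ell_im_i/3}.$$
Substituting into \eqref{equation:6}, squaring, and summing over $i$, we obtain
$$\sum_i(p_i-2)^2\ell_i\leq\frac{4\pi}3\Big(\frac{4\rho}{\vol(\Delta)}\Big)^2\vol(M).$$
Let $\Delta$ tend to a regular ideal tetrahedron. Then $\vol(\Delta)\to v_3$ and $\rho\to\operatorname{artanh}\frac13=\frac12\log2$. The constant tends to $\frac{4\pi}3(2\log2/v_3)^2=7.81\ldots<8$. $\square$

\end{document}
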